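# Stability of the Marques–Neves sphere theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Marques and Neves conjectured that three-spheres with scalar curvature at least $6-o(1)$, no closed minimal surface of area below $4\pi-o(1)$, and bounded diameter and volume converge to the round sphere in the intrinsic flat sense. We show that this is false as stated. We prove that it becomes true, in the Gromov–Hausdorff sense and without the diameter and volume bounds, after removing sets of vanishing boundary area. Under any uniform lower Ricci bound, nothing needs to be removed.

## 1. Introduction

Let $\operatorname{MinA}(g)$ be the infimum of the areas of closed minimal surfaces in a closed three-manifold. By Marques–Neves [MN] and Song [So], the conditions $R\ge6$ and $\operatorname{MinA}\ge4\pi$ characterize the unit sphere $(S^3,g_0)$.

**Conjecture** (Marques–Neves; [Sor, Conjecture 9.1], [SS, Conjecture 1.1]). *If metrics $g_j$ on $S^3$ have bounded diameter and volume and satisfy*
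$$R_{g_j}\ge6-o(1),\qquad \operatorname{MinA}(g_j)\ge4\pi-o(1),\tag{1.1}$$
*then they converge to $g_0$ in the intrinsic flat sense.*

The best previous results known to us are the following.

- Bamler–Máximo [BM] proved stability under positive sectional curvature, with $C^0$ convergence and with the Simon–Smith width in place of MinA.
- Stufflebeam–Sweeney [SS] proved the conjecture, and a version with excised sets, in rotational symmetry.
- Sweeney [Sw] gave counterexamples when the MinA hypothesis is weakened to one on the width.
- Kazaras–Xu [KX] constructed "drawstrings", which destroy convergence and keep $\operatorname{MinA}\ge A_0$ for an unspecified $A_0>0$.

We settle the problem without symmetry or further curvature assumptions. The mode of convergence in Theorem A is the one Dong–Song [DS] introduced for the positive mass theorem.

**Theorem A.** *Let $(M_j,g_j)$ be closed connected oriented three-manifolds satisfying (1.1). For large $j$ there are connected open sets $G_j\subset M_j$ and smooth maps $\Psi_j:G_j\to S^3$ such that:*

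1. *$\mathcal H^2(\partial G_j)\to0$.*
2. *$\sup_{G_j}|\Psi_j^*g_0-g_j|_{g_j}\to0$, and $(\Psi_j)_*\mathrm{vol}\to\mathrm{vol}_{g_0}$ in total variation.*
3. *$\Psi_j$ is an $o(1)$-Gromov–Hausdorff approximation for the induced length metric of $G_j$.*
4. *$M_j\setminus G_j$ can be swept out with vanishing area: it is joined to $\emptyset$ by arbitrarily fine chains (§2) of sets of perimeter at most $\mathcal H^2(\partial G_j)$.*

*The hypothesis on MinA can be weakened to the following: the Almgren–Pitts width is at least $4\pi-o(1)$, and there is no closed embedded two-sided stable minimal surface.*

**Corollary B.** *If also $\operatorname{Ric}_{g_j}\ge-\Lambda$ for a fixed $\Lambda$, then $M_j\to(S^3,g_0)$ in the Gromov–Hausdorff and intrinsic flat senses, and the volumes converge.*

**Theorem C.** *The conjecture as stated is false. For every $N>0$ there are smooth metrics $g_j$ on $S^3$ satisfying (1.1), with $e^{-2N}g_0\le g_j\le e^{3N}g_0$ and $\mathrm{vol}(g_j)\to2\pi^2$, such that no subsequence converges to $g_0$ in the intrinsic flat or Gromov–Hausdorff sense.*

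**Method.** Máximo–Stufflebeam [MS] proved the two-dimensional analogue. Their idea is that a degenerate limit has a cheap sweepout, which can be transplanted to the sequence while the small uncontrolled pieces are swept out separately. This contradicts the width bound.

In §2 we turn this idea into a calculus of "small" sets. It prevents a free boundary from running across the manifold (§3), which yields harmonic functions modelled on $\cot r$ (§4). A soap bubble and a spinor then produce one round region (§§5–6). Small sets allow us to continue this region (§7), and a transplanted sweepout excludes $\mathbb{RP}^3$ (§8).

**Notation.** We write $|\cdot|$ for volume or area and $P$ for perimeter, and we often omit the index $j$. Mean curvature is positive on Euclidean spheres.

## 2. Small sets

The space $\mathcal C_A=\{E\subset M:P(E)\le A\}$ is compact in $L^1$. A *$\delta$-chain* is a finite sequence of sets whose consecutive symmetric differences have volume less than $\delta$. Let $\mathrm w(g)$ be the infimum of those $A$ such that, for every $\delta$, some $\delta$-chain in $\mathcal C_A$ joins $\emptyset$ to $M$.

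Pitts' interpolation lemma [ZZ, Lemma A.1] refines a sufficiently fine chain to one that is arbitrarily fine in mass, with arbitrarily small increase of perimeter. So $\mathrm w(g)$ is at least the Almgren–Pitts width, which is at least $\operatorname{MinA}(g)$ by the min-max theorem [Pi]. A connected two-sided stable minimal surface has area at most $8\pi/\min R$, so (1.1) excludes such surfaces for large $j$.

After rescaling, we may therefore assume in §§2–8 that $R\ge6$ and that there is no closed embedded two-sided stable minimal surface. We choose
$$A=A_j<\min(\mathrm w(g_j),4\pi),\qquad \lambda:=4\pi/A\to1.$$
Area minimization gives $H_2(M;\mathbb Z)=0$, so every closed connected two-sided surface separates $M$.

Fix $\delta=\delta_j$ such that no $\delta$-chain in $\mathcal C_A$ joins $\emptyset$ to $M$. Call $E\in\mathcal C_A$ *small* if such a chain joins it to $\emptyset$, and *large* if one joins it to $M$. Both classes are closed, and both are preserved by changes of volume less than $\delta$ within $\mathcal C_A$. The structure resembles a Robertson–Seymour tangle.

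**Lemma 2.1.**

(a) *Each $E\in\mathcal C_A$ is small or large, and it is small exactly when $E^c$ is large. A small $E$ is joined to $\emptyset$ by arbitrarily fine chains in $\mathcal C_{P(E)}$.*

(b) *If $E,F$ are small and $P(E)+P(F)\le A$, then $E\cup F$ is small.*

(c) *If $E\in\mathcal C_A$ is contained in a small set, then $E$ is small.*

*Proof.* The boundary of an $L^1$-local minimizer of perimeter is a two-sided stable minimal surface. So the only local minimizers are $\emptyset$ and $M$.

(a) For $\delta'\le\delta$, minimize $P$ over the sets joined to $E$ by $\delta'$-chains in $\mathcal C_{P(E)}$. The minimizer is a local minimizer.

(b) Take the union of $F$ with each set of the chain in (a).

(c) Otherwise minimize $P(E)+P(F)$ over pairs $E\subset F$ with $E$ large and $F$ small. Then $F\ne\emptyset,M$, so there is $F'$ with $|F\triangle F'|<\delta$ and $P(F')<P(F)$. Since
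$$P(E\cap F')+P(E\cup F')\le P(E)+P(F'),$$
one of $(E\cap F',F)$ and $(E,E\cup F')$ is a better pair. ∎

## 3. A free boundary problem

In this section $j$ is fixed. We use a Perron method for the Bernoulli problem, in the spirit of Beurling and Caffarelli, restricted to functions with small support.

**Proposition 3.1.** *Let $K$ be a small compact connected smooth domain with $|\partial K|<A$. There is a Lipschitz function $v:M\to[0,L]$, equal to $L$ on $K$, with the following properties, where $\Omega=\{v>0\}$ and $Z=\{v=0\}$:*

1. *$v$ is harmonic on $\Omega\setminus K$ and $\int_{\partial K}|\nabla v|=4\pi$.*
2. *$\Omega$ is small, and $Z$ is nonempty and connected.*
3. *$\limsup_{x\to Z}|\nabla v|(x)\le\lambda$.*

*If $K$ is a ball of sufficiently small radius $\epsilon$, we may take $L\ge3/(16\epsilon)$.*

*Proof.* Call a continuous $v\ge0$ *admissible* if the following hold.

- It is a positive constant on $K$.
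- Near $\partial K$ it is smooth up to the boundary from outside, with flux $\int_{\partial K}|\nabla v|\le4\pi$.
- The set $\{v>0\}$ is small.
- As measures on $M\setminus K$,
$$\Delta v\ge\lambda\,\mathcal H^2\llcorner\partial^*\{v>0\}.\tag{3.1}$$

The mass of $\Delta v$ on $M\setminus K$ is the flux. Hence (3.1) and the flux bound already imply $P(\{v>0\})\le A$.

Admissible functions exist. Take $\lambda'(t+Ct^2)$, where $t=(\tau-d_K)_+$ and $\lambda<\lambda'<4\pi/|\partial K|$, with $C$ large and then $\tau$ small. For a tiny ball use $\frac\epsilon4(\max(d,\epsilon)^{-2}-(2\epsilon)^{-2})_+$, where $d$ is the distance from its centre.

Admissible functions are uniformly bounded. Indeed $v\le L:=v|_K$ and $\int|\nabla v|^2\le4\pi L$. Since $v$ vanishes on a set of volume at least $\delta$, the Poincaré inequality bounds $L$.

*A maximal function.* Put $J(v)=\int_M\big(v+\operatorname{dist}(\cdot,\{v=0\})\big)$. Starting from the function above, choose admissible $v_{i+1}\ge v_i$ with $J(v_{i+1})$ within $1/i$ of the supremum over admissible majorants of $v_i$. Then
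$$J(w_i)-J(v_i)\to0\quad\text{for all admissible }w_i\ge v_i.\tag{3.2}$$
The set $\Omega=\bigcup\{v_i>0\}$ is small. Let $Z=\Omega^c$.

If $K\Subset O\Subset\Omega$ with $O$ smooth, harmonic replacement on $O\setminus K$ preserves admissibility for large $i$. By (3.2), $\lim v_i$ agrees almost everywhere with a function $v$ that is positive on $\Omega$, harmonic on $\Omega\setminus K$ and zero on $Z$. Its flux is $4\pi$, since otherwise we could multiply the replacements by a constant greater than one. Below, $w_i$ denotes such replacements. They converge uniformly to $v$ on any prescribed compact subset of $\Omega$.

*$Z$ is connected.* Otherwise cover $Z$ by open sets $O_1,O_2$ that both meet $Z$ and have disjoint closures missing $K$. For large $i$ they cover the large set $\{w_i=0\}$. By Lemma 2.1(b) one of its two parts is large, say the part in $O_2$ for infinitely many $i$. Replace $w_i$ by $\max(w_i,c)$ on $O_1$, where $0<c<\min_{\partial O_1}v$. The result is admissible and contradicts (3.2).

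*Barrier principle.* Let $O$ be open, with $|O|<\delta$ and $\bar O\cap K=\emptyset$. Let $b$ be smooth and subharmonic near $\bar O$, with $|\nabla b|\ge\lambda$ on $\{b=0\}$. We claim:
$$b<v\text{ on }\partial O\cap\{b\ge0\}\quad\Longrightarrow\quad O\cap\{b>0\}\subset\Omega.\tag{3.3}$$
By (3.2), it suffices to show that replacing $w_i$ by $\max(w_i,b_+)$ on $O$ preserves (3.1). Smallness is then preserved too, because $|O|<\delta$.

If $f\ge0$ is a difference of continuous subharmonic functions, then $\Delta f\ge0$ on $\{f=0\}$. Indeed, for a test function $\xi\ge0$,
$$\int\xi\,(1-f/t)_+\,d(\Delta f)\ge-\int_{\{0<f<t\}}|\nabla\xi||\nabla f|\to0\qquad(t\to0).$$
So on its zero set the maximum has Laplacian at least that of $w_i$ and at least that of $b_+$. Up to a null set, the reduced boundary of a union lies in the union of the reduced boundaries. This proves (3.1), and hence (3.3).

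*Lipschitz bound.* Let $x\in\Omega$, with $d=\operatorname{dist}(x,Z)$ small. On $B(x,2d)\setminus\bar B(x,d/2)$ use the barrier $b=2\lambda d\,(d^2/d(x,\cdot)^2-4/9)$. If $v(x)/d$ were large, Harnack's inequality and (3.3) would give $B(x,3d/2)\subset\Omega$, which is false. Hence $v\le C\operatorname{dist}(\cdot,Z)$, and $v$ is Lipschitz.

*Sharp slope.* We use the blow-up argument of Alt–Caffarelli. Let $\mu=\limsup_{x\to Z}|\nabla v|$, and suppose $\mu>\lambda$. Blow up at points realizing $\mu$, at the scale of their distance to $Z$. The limit $u\ge0$ is $\mu$-Lipschitz, is harmonic where positive, and has $|\nabla u|=\mu$ at a point where it is positive.

Apply the strong maximum principle to a directional derivative. In suitable coordinates it gives $u=\mu x_3$ on $\{x_3>0\}$. The origin is a limit of rescaled points of $Z$, since otherwise $u$ would be harmonic near one of its zeros.

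On the unit ball take
$$b=\mu'\big(x_3+\eta(3x_3^2-x_1^2-x_2^2)+\eta/2\big),\qquad\lambda<\mu'<\mu.$$
For small $\eta>0$ we have $\Delta b>0$, $|\nabla b|>\lambda$ and $b(0)>0$. On the part of the unit sphere where $b\ge0$, we have $x_3>0$ and $b<\mu x_3$. These strict inequalities persist before the limit and contradict (3.3). ∎

By the maximum principle, $\{v>s\}$ and $\{v<s\}$ are connected for $0<s<L$. Since two-sided surfaces separate, every regular level $\Sigma_s=\{v=s\}$ is connected.

## 4. Monotonicity

Write $v=\cot r$ and $L=\cot r_K$. Put $\rho=|\nabla r|$ and, on $\Omega\setminus K$,
$$T=\nabla^2r-\cot r\,(\rho^2g-dr^2).$$
There we have $\Delta r=2\rho^2\cot r$ and $|\nabla\rho|\le|T|$. On the round hemisphere, $\rho=1$ and $T=0$.

**Proposition 4.1.** *Suppose that, for a fixed $a\in[0,\pi/4)$,*
$$|\partial K_j|\le4\pi\sin^2a+o(1),\qquad\int_{\partial K_j}H^2\le16\pi\cos^2a+o(1).\tag{4.1}$$
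*Then $\sin r_K\sin^2(a-r_K)\to0$. Moreover, for all $t<\pi/2$ and $\eta>0$,*
$$\int_{\{r_K<r<t\}}\big(|T|+\rho|1-\rho|+\rho(1-\rho)^2\big)\to0,\qquad\int_{\{|\rho-1|>\eta\}}\rho^2\to0.\tag{4.2}$$

*Proof.* We use a spherical relative of the monotone quantities in [MW, AMO]. Let $W(s)=\int_{\Sigma_s}|\nabla v|^2$. Then $W'=\int_{\Sigma_s}H|\nabla v|$, for the normal $-\nabla v/|\nabla v|$. Since $\chi(\Sigma_s)\le2$, Stern's inequality [St, BKKS] gives, in the sense of distributions,
$$W''\ge-4\pi+\frac12\int_{\Sigma_s}\Big(\frac{|\nabla^2v|^2}{|\nabla v|^2}+R\Big).$$
Substitute
$$\frac{|\nabla^2v|^2}{2|\nabla v|^2}=\frac{|T|^2}{2\rho^2}+3s\rho H-3s^2\rho^2,\qquad\frac R2\ge3(1-\rho)^2+6\rho-3\rho^2.$$
Using $|\nabla v|=(1+s^2)\rho$ and the flux $4\pi$, we obtain
$$W''\ge e(s)-4\pi+\frac{24\pi+3sW'-3W}{1+s^2},\qquad e(s)=\int_{\Sigma_s}\Big(\frac{|T|^2}{2\rho^2}+3(1-\rho)^2\Big).$$
Therefore
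$$m(s)=\frac{W-sW'+4\pi(s^2-1)}{(1+s^2)^{3/2}}\quad\text{satisfies}\quad m'\le-\frac{s\,e(s)}{(1+s^2)^{3/2}}.$$

As $s\to0$ we have $\limsup W\le4\pi\lambda$. Since $W$ is bounded, $\liminf(-sW')\le0$. So $m(0+)\le4\pi(\lambda-1)$.

On $\partial K$, use $|\nabla v|^2-LH|\nabla v|\ge2|\nabla v|-(1+LH/2)^2$. With (4.1) and Minkowski's inequality this gives
$$m(L)\ge4\pi\frac{1+L^2-(\sin a+L\cos a)^2}{(1+L^2)^{3/2}}-o(1)=4\pi\sin r_K\sin^2(a-r_K)-o(1).$$
By the coarea formula,
$$4\pi\sin r_K\sin^2(a-r_K)+\int_{\{r_K<r<\pi/2\}}\cos r\Big(\frac{|T|^2}{2\rho}+3\rho(1-\rho)^2\Big)\le4\pi(\lambda-1)+o(1).$$
The flux also gives, for bounded $\beta$,
$$\int_M\beta(r)\rho^2=4\pi\int_{r_K}^{\pi/2}\beta(t)\sin^2t\,dt.\tag{4.3}$$
Now (4.2) follows from Cauchy–Schwarz, the inequality $\rho\le C(\rho^2+\rho(1-\rho)^2)$, and (4.3) near $r=\pi/2$. ∎

## 5. One almost round surface

In §§5–6, $K_j$ is a ball of radius $\epsilon_j\to0$, so small that $\epsilon_jH\to2$ and (4.1) holds with $a=0$. The estimates (4.2) are only integral, and we do not yet know that the level sets are not collapsing. We use a weighted $\mu$-bubble, in Gromov's sense, to find a better surface.

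**Proposition 5.1.** *Along a subsequence there are $r_0\in(0,\pi/2)$ and smooth domains $N$ with $K\Subset N\Subset\Omega$, bounded by spheres $\Sigma$, such that*
$$\int_\Sigma\big(|r-r_0|^2+|\nabla r-\nu|^2+|H-2\cot r_0|^2\big)\to0.$$
*The conformal class of $\Sigma$ contains a unit round metric $\gamma_0$ with $\int_\Sigma|dA-\sin^2r_0\,dA_{\gamma_0}|\to0$.*

We first prove a lemma on surfaces. Here $\mathsf K$ denotes Gauss curvature.

**Lemma 5.2.** *Let $\gamma_j$ be metrics on $S^2$ with area tending to $4\pi$. Suppose that $-\Delta+\mathsf K-q_j\ge0$, where $q_j\ge0$ is smooth and $\int|q_j-1|\to0$. Then $dA_{\gamma_j}$ is $o(1)$-close in total variation to the area form of a unit round metric conformal to $\gamma_j$.*

*Proof.* Let $e^u$ be the first eigenfunction, so that $\mathsf K-\Delta u\ge q+|\nabla u|^2$. By Gauss–Bonnet, $\int|\nabla u|^2\to0$, and the nonnegative measure $\kappa=(\mathsf K-\Delta u)\,dA$ is $o(1)$-close to $dA$.

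Choose a stereographic coordinate in which $\kappa(B_1(0))=\sup_z\kappa(B_1(z))=1$. Write $\gamma_j=e^{2w}|dz|^2$. Up to a constant, $w+u$ is the logarithmic potential of $\kappa$. So after subtracting constants it is precompact in $L^1_{loc}$, and by Jensen's inequality its exponential is bounded in $L^8_{loc}$ (the Brezis–Merle estimate). By Moser–Trudinger, $u$ tends to zero modulo constants, with all exponential moments locally bounded.

Since $\int_{B_1}e^{2w}\to1$, the remaining constant is bounded. Hence $e^{2w}$ subconverges in $L^1_{loc}$, and the limit solves $-\Delta w=e^{2w}$ with finite area. By Chen–Li [CL], such a solution is round and has area $4\pi$. No area is lost, so the convergence holds in $L^1(\mathbb C)$. ∎

*Proof of Proposition 5.1.*

**Step 1: weights.** Fix a large $v_1$. Let $p(v)=v^2+v$ for $v\le v_1$ and $p(v)=v^2+1$ for $v\ge2v_1$, interpolated by a fixed cutoff in $v/v_1$.

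For every sufficiently large $v_0>2v_1$ there is a smooth nondecreasing $k(v)$ such that:

- $k=-8(1+1/v)$ for $v\le v_1$;
- $vk'\le1+2k_+$ for $v\ge v_1$;
- $k$ vanishes only at $v_0$, and $k'(v_0)=0$;
- $k=cv^2$ for large $v$, with $c>0$.

By (4.2), along a subsequence we can choose $v_0=\cot r_0$ to be regular for all $j$, with $\int_{\Sigma_{v_0}}(1-\rho)^2\to0$. Then $p(v_0)|\Sigma_{v_0}|\to4\pi$.

Over $K\subset F\subset\Omega$, minimize
$$\mathcal A(F)=\int_{\partial^*F\cap\Omega}p(v)+\int_{F\triangle\{v>v_0\}}p(v)|k(v)|.$$
A minimizer exists, and $\mathcal A(F)\le4\pi+o(1)$.

**Step 2: the constraints are inactive.** Since $k(L)\ge c'\epsilon^{-2}$, we have $\operatorname{div}(p\nabla d_K)<pk$ on a collar of $K$. So $F$ contains that collar.

Near $Z$ we have $|\nabla v|\le2$ and $p|k|\ge8$. Let $V(s)=|F\cap\{v<s\}|$. Comparison with $F\cap\{v>s\}$ gives $8V\le2s(1+s)V'$, so $V(s)=O(s^4)$.

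Suppose $x\in\partial F$ with $v(x)=s$ small and positive. On $B(x,s/4)$ we have $p\asymp s$ and $|k|\le C/s$. The standard density estimate then gives $|F\cap B(x,s/4)|\ge cs^3$, a contradiction.

Thus $F\Subset\Omega$ and $\partial F$ is smooth. Some boundary component $\Sigma$ of the component of $F$ containing $K$ separates $K$ from the connected set $Z$. Let $N$ be the side containing $K$. Then $\int_\Sigma-\partial_\nu v=4\pi$.

**Step 3: localization.** Fix a Lipschitz $\chi\ge0$, supported in $[1/2,2]$, with $\chi(1)=1$ and $\rho\chi(\rho)\le1$. For $\zeta\ge0$ compactly supported in $(0,\infty)$, put $Y=-\zeta(v)\chi(\rho)\nabla v$. Then
$$|Y|\le\zeta\,(1+v^2),\qquad|\operatorname{div}Y|\le2|\zeta'|(1+v^2)^2+C|T|.$$
Take $\zeta=(2v-1)_+$ on $[0,1]$ and $\zeta=1$ on $[1,v_0+1]$, and let it decrease slowly to zero where $k=cv^2$. Then $|Y|\le p$ and $2|\zeta'|(1+v^2)^2\le p|k|/2$. The flux of $Y$ through $\Sigma_{v_0}$ tends to $4\pi$, so
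$$\int_{\partial F}p\ge4\pi-\frac12\int_{F\triangle\{v>v_0\}}p|k|-o(1).$$
Hence the volume term of $\mathcal A(F)$ tends to zero. Repeat the argument with $\zeta\le1$ supported near $v_0$ and equal to one on a smaller neighbourhood. It shows that the measure $p\,dA$ on $\partial F$ concentrates at $v=v_0$.

So for some $\eta_j\to0$, the set $\Sigma'=\Sigma\cap\{|v-v_0|<\eta_j\}$ satisfies $\int_{\Sigma\setminus\Sigma'}p\to0$.

**Step 4: stability.** Put $\ell=p'/p$, $\alpha=-2\ell'-\ell^2/2$ and $\beta=2k'-k\ell$. The first variation gives $H=k-\ell\,\partial_\nu v$. In the metric $pg$, the surface has prescribed mean curvature $k/\sqrt p$, and the ambient scalar curvature is $p^{-1}(R+\alpha|\nabla v|^2)$. The second variation and the Gauss equation give
$$\int_\Sigma\big(|\nabla u|^2+p\,\mathsf K_{pg}u^2\big)\ge\int_\Sigma qu^2,\qquad2q=6+\tfrac32k^2+\alpha|\nabla v|^2+\beta\,\partial_\nu v.\tag{5.1}$$

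For $v\le v_1$, completing the square gives
$$2q\ge6+\frac32\Big(H+\frac{4\,\partial_\nu v}{3(1+v)}\Big)^2+\frac{4|\nabla v|^2}{3(1+v)^2}.$$
For $v\ge v_1$, both $v\ell$ and $v^2\alpha$ lie in $[1.9,2.1]$, and so $|v\beta|\le2+2.1|k|$. Hence $q\ge c(1+k^2+|\nabla v|^2/v^2)$ there. Consequently, on all of $\Sigma$,
$$1+\rho^2+H^2\le Cq,\qquad|\nabla v|\le\tfrac25q+Cp.\tag{5.2}$$
For the second inequality, use $q\ge\sqrt8|\nabla v|/(1+v)$ when $v\le0.1$, and $|\nabla v|^2\le Cpq$ otherwise.

Taking $u=1$ in (5.1) shows that $\Sigma$ is a sphere and that $\int_\Sigma q\le4\pi$. Let $\tau=2-6\sin^2r_0\in(1,2)$. Then
$$\int_\Sigma\big(q+(\tau-1)p+\tau\,\partial_\nu v\big)\le o(1).$$
Off $\Sigma'$ the integrand is at least $q/5-Cp$. On $\Sigma'$ it equals
$$\tfrac\tau2\,p(1-\rho)^2+\tau p(\rho-\partial_\nu r)+o(1)q.$$
Thus $\int_{\Sigma\setminus\Sigma'}q\to0$ and $\int_{\Sigma'}|\nabla r-\nu|^2\to0$. Together with (5.2) and the formula for $H$, this proves the first assertion.

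It also gives $\int_\Sigma|q-p|\to0$ and, by the flux, $\int_\Sigma p\to4\pi$. Now apply Lemma 5.2 to $pg|_\Sigma$ with potential $q/p$. ∎

It suffices to prove Theorem A along some subsequence of every subsequence. From now on, all limits in $j$ are taken along a fixed free ultrafilter on the subsequence just chosen.

## 6. The first chart

### 6.1 An almost parallel spinor

Let $\phi(r)$ equal one near $r\le r_K$ and solve $\phi''+2\cot r\,\phi'=\frac34\beta_j\phi$. Here $\beta_j$ is a cutoff that rises from $0$ to $1$ at $r=o(1)$. Then $\phi\to\sec(r/2)$ in $C^1[0,\pi/2]$. The metric $\tilde g=\phi^4g$ is smooth on $N$, and
$$\phi^4\tilde R\ge6-6\rho^2.$$
Write $\tilde g|_\Sigma=e^{2w}\gamma_0$. By Proposition 5.1, in $L^2(\gamma_0)$,
$$e^w\to2\tan(r_0/2),\qquad\rho e^w\to2\tan(r_0/2),\qquad\tilde He^w\to2.\tag{6.1}$$

**Lemma 6.1.** *There are spinors $\psi$ on $(N,\tilde g)$ with $\int_N|\tilde\nabla\psi|^2\to0$ and $|\psi|\to1$ in measure on $\Sigma$.*

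*Proof.* We use Witten's method with boundary, as developed by Herzlich and by Hijazi–Montiel–Zhang. Let $D_0$ be the Dirac operator of $\gamma_0$. Its least positive eigenvalue is $1$. That eigenspace has complex dimension two and consists of spinors of constant length.

Impose the boundary condition $\varphi:=e^{w/2}\psi|_\Sigma=\varphi_1+\varphi_-$, with $\varphi_1$ in this eigenspace and $\varphi_-$ in the negative spectral subspace. Without $\varphi_1$, this condition is joined to the Atiyah–Patodi–Singer condition by deforming the conformal factor. The principal symbol stays fixed, and no eigenvalue crosses zero because $S^2$ has no harmonic spinors. That problem is therefore elliptic of index zero, and ours has index two (see [BB]).

Choose a harmonic $\psi$ with $\|\varphi_1\|_2^2+\|\varphi_-\|^2_{H^{1/2}}=1$, where the $H^{1/2}$ norm is defined by $|D_0|$. The Lichnerowicz formula and conformal covariance give
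$$\int_N\Big(|\tilde\nabla\psi|^2+\frac{\tilde R}4|\psi|^2\Big)d\tilde V=\int_\Sigma\Big(\langle D_0\varphi,\varphi\rangle-\frac{\tilde He^w}2|\varphi|^2\Big)dA_{\gamma_0}=-\|\varphi_-\|^2_{H^{1/2}}+o(1).\tag{6.2}$$
The last step uses (6.1) and $H^{1/2}\subset L^4$.

It remains to absorb the negative part of $\tilde R$. The function $h=\sin(\sqrt3r)/\sin r$ is positive and decreasing on $[0,\pi/2]$, and satisfies $-\Delta h\ge2\rho^2h$ weakly on $N$. Since $\Delta\phi\ge0$, using $h/\phi$ as a supersolution gives
$$2\int_N\phi^2\rho^2u^2\le\int_N\phi^2|\nabla u|^2+C\int_\Sigma\rho u^2.$$
Take $u=(|\psi|-m_j)_+$, where $m_j\to\infty$ so slowly that $m_j^2\int(\rho^2-1)_+\to0$. This is possible by (4.2). The boundary term is at most
$$C\|\rho e^w1_{\{|\psi|>m_j\}}\|_2\,\|\varphi\|_4^2=o(1).$$
Since $|\psi|^2\le\frac76u^2+7m_j^2$, Kato's inequality gives
$$\frac32\int_N\phi^2(\rho^2-1)_+|\psi|^2\le\frac78\int_N|\tilde\nabla\psi|^2d\tilde V+o(1).$$
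By (6.2), both $\tilde\nabla\psi$ and $\varphi_-$ tend to zero. So $|\psi|$ tends in measure on $\Sigma$ to a positive constant, and we rescale it to one. ∎

### 6.2 Charts

On $\mathcal E=TM\oplus\mathbb R$, with $\mathbf n=(0,1)$, consider the metric connection
$$D_X(Y,c)=(\nabla_XY+cX,\ Xc-\langle X,Y\rangle).$$
On $S^3$ this is the flat connection of $\mathbb R^4$. For $f=\cos r$ and $\sigma=(\nabla f,f)$,
$$D\sigma=\big(-\sin r\,T+\cos r\,(1-\rho^2)g,\ 0\big).\tag{6.3}$$

**Definition.** A *chart* over a connected open set $U\subset S^3$ is a sequence of compact piecewise smooth regions $V_j\subset M_j$ and smooth fibrewise isometries $I_j:\mathcal E|_{V_j}\to\mathbb R^4$. With $\Phi_j=I_j\mathbf n:V_j\to S^3$, we require:

- **(C1)** for each compact $C\subset U$, $\int_{\Phi_j^{-1}C}|DI_j|+|\partial V_j\cap\Phi_j^{-1}C|\to0$;
- **(C2)** $(\Phi_j)_*\mathrm{vol}\to\mathrm{vol}$ weakly on $U$.

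Note that $d\Phi_j=I_j|_{TM}+O(|DI_j|)$. A vector field $X$ compactly supported in $U$ lifts to $X_j=I_j^{-1}(X\circ\Phi_j)$, and
$$\operatorname{div}X_j=(\operatorname{div}X)\circ\Phi_j+O(|DI_j|\,\|X\|_{C^1}).$$
So for uniformly bounded $BV$ functions $u_j$, condition (C1) gives
$$\Big|\int_{V_j}u_j\,(\operatorname{div}X)\circ\Phi_j\Big|\le\int_{V_j}|X\circ\Phi_j|\,|\nabla u_j|+o(1)\|X\|_{C^1}.\tag{6.4}$$
Taking $u_j=1$, we see that (C1) and a volume bound already force $(\Phi_j)_*\mathrm{vol}$ to converge to a *constant multiple* of $\mathrm{vol}$ on $U$.

**Lemma 6.2.** *There is a chart over $U=\{0<d(e_4,\cdot)<r_0\}$.*

*Proof.* For continuous $\beta$, let $y(r)=\sin^{-2}r\int_{r_K}^r\beta\sin^2$. Then $\operatorname{div}(y\nabla r)=\beta(r)\rho^2$. Integrate by parts against $u=1$ and against $u=(1-||\psi|-1|)_+$. In both cases,
$$\int_Nu\,\beta(r)\rho^2\to4\pi\int_0^{r_0}\beta\sin^2.\tag{6.5}$$
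Let $Q=((\rho-1)^2+(|\psi|-1)^2)^{1/2}$ and
$$V_j=N\cap\{t_j\le r\le r_0-t_j\}\cap\{Q\le\eta_j\}.$$
By (4.2), Lemma 6.1 and the coarea formula, we can let $t_j,\eta_j\to0$ so that the part of $\partial V_j$ in $\Sigma\cup\{Q=\eta_j\}$ has vanishing area. If they tend to zero slowly enough, (6.5) shows that the distribution of $r$ on $V_j$ tends to $4\pi\sin^2r\,dr$ on $(0,r_0)$.

In dimension three, the unit spinor $\psi/|\psi|$ determines a $\tilde g$-orthonormal frame whose covariant derivative is $O(|\tilde\nabla\psi|)$ on $V_j$. Rescale it to a $g$-orthonormal frame $\varepsilon_1,\varepsilon_2,\varepsilon_3$. Put
$$\sigma_4=(-\sin r\,\nabla r/\rho,\ \cos r),\qquad c_i=\frac{\langle\varepsilon_i,\sigma_4\rangle}{1+f},\qquad\sigma_i=\varepsilon_i-c_i(\sigma_4+\mathbf n)\quad(i\le3).$$
These form an orthonormal frame of $\mathcal E$. Modulo errors that tend to zero in $L^1$ on compact ranges of $r$, (6.3) and the conformal change formula give
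$$D\sigma_4=0,\qquad D_X\varepsilon_i=c_iX-\frac{\langle X,\varepsilon_i\rangle}{1+f}(\sigma_4+\mathbf n),\qquad Xc_i=-\frac{\langle X,\varepsilon_i\rangle}{1+f}.$$
Hence $D\sigma_i\to0$. Let $I_j$ send $\sigma_i$ to $e_i$. Then (C1) holds. Since $d(e_4,\Phi_j)=r$, the constant multiple above equals one. ∎

## 7. Continuation of charts

**Lemma 7.1.** *In a chart, let $u_j$ be uniformly bounded, with bounded variation over compact subsets of $U$. Then there is $u\in BV_{loc}(U)$ such that $u_j-u\circ\Phi_j\to0$ in $L^1$ over compact sets, and $|\nabla u|\le\lim(\Phi_j)_*|\nabla u_j|$.*

*Proof.* Assume $u_j\ge0$, and let $\mu_j=(\Phi_j)_*(u_j\mathrm{vol})$. We recall the argument of Allard's strong constancy lemma (see [DR]). After localizing in coordinates, (6.4) says that $\nabla\mu_j=a_j+\operatorname{div}b_j$, where the measures $a_j$ are bounded and $b_j\to0$. Mollifying at arbitrarily small scales, we may treat them as functions. Then
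$$\mu_j=\Delta^{-1}\operatorname{div}a_j+\Delta^{-1}\operatorname{div}\operatorname{div}b_j.$$
The first term is precompact in $L^1_{loc}$. The second tends to zero as a distribution, and in measure by the weak $(1,1)$ estimate. Since $\mu_j\ge0$, its negative part is dominated by the first term. So it tends to zero in $L^1_{loc}$.

Thus $\mu_j\to u\,\mathrm{vol}$ locally in total variation, and likewise $(\Phi_j)_*\mathrm{vol}\to\mathrm{vol}$. The Jacobian of $\Phi_j$ tends to one in measure. By the area formula, $\Phi_j$ is therefore injective off a set of vanishing volume, locally over $U$. This gives $u_j-u\circ\Phi_j\to0$. The gradient bound follows from (6.4). ∎

Two charts *agree* over an open set $O$ if
$$\xi(\Phi_j)I_j1_{V_j}-\xi(\Phi'_j)I'_j1_{V'_j}\to0\quad\text{in }L^1(M_j)\text{ for all }\xi\in C_c(O).$$
This is a local equivalence relation.

**Lemma 7.2.** *Given two charts, let $\gamma_j=I_j'I_j^{-1}:V_j\cap V_j'\to O(4)$. Suppose that $(x,\gamma)$ lies in the support of the limit of $(\Phi_j,\gamma_j)_*\mathrm{vol}$, with $x\in U$ and $\gamma x\in U'$. Then $\gamma I$ and $I'$ agree over the component of $\gamma U\cap U'$ containing $\gamma x$.*

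*Proof.* Let $O\Subset U\cap\gamma^{-1}U'$ be a connected neighbourhood of $x$. Note that $\Phi_j'=\gamma_j\Phi_j$. For small $\eta$, (C1) and the coarea formula give $\eta_j\in(\eta,2\eta)$ such that $\{|\gamma_j-\gamma|<\eta_j\}$ has vanishing perimeter over $O$. By Lemma 7.1 its indicator tends to a constant, which is $0$ or $1$. The hypothesis excludes $0$. Let $\eta\to0$ and use (C2) for both charts. ∎

**Lemma 7.3.** *Let $B\Subset U$ be a ball. There are $b,C>0$, depending only on its radius, with the following property. If $E_j$ are small and $\lim P(E_j)<b$, then their limit $S\subset B$ satisfies $|S|\le|B|/2$ and $|S|\le C(\lim P(E_j))^{3/2}$.*

*Proof.* Let $b$ be the least relative perimeter of a subset of $B$ with half its volume. Suppose $|S|>|B|/2$. The fine chains of Lemma 2.1(a) then contain sets of perimeter at most $P(E_j)$ whose limit has exactly half the volume of $B$. This contradicts Lemma 7.1. The last bound is the relative isoperimetric inequality. ∎

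We can now centre a harmonic function at any point of a chart.

**Proposition 7.4.** *Let $B\Subset U$ be a ball of radius less than $1/2$. Let $B(y,4a)\subset B$, with $a$ sufficiently small in terms of the radius of $B$. There are domains $K_j$ as in Proposition 3.1, satisfying (4.1), for which:*

- *$r_K\to a$;*
- *$r\to\max(a,d(y,\cdot))$ in measure over $B$;*
- *$I_j\sigma\to y$ in measure over $B\setminus\bar B(y,a)$.*

*Proof.*

**Step 1: the domains.** Let $d=d(y,\cdot)$ and $X=\zeta(d)\nabla d$. Here $0\le\zeta\le1$ is smooth, supported in $(0,2a)$, and equal to one only at $a$. Choose a smooth $h$ on $S^3$ such that $h-\operatorname{div}X$ has the sign of $a-d$, and $h=-1$ for $d\ge3a$. Then $h=2\cot a$ on $\{d=a\}$.

Extend $h\circ\Phi_j$ to a uniformly bounded smooth function $h_j$ on $M_j$, equal to $-1$ off $V_j$ except on a set of vanishing volume. Let $F_j$ minimize $P(F)-\int_Fh_j$. Its boundary is smooth and has $H=h_j$.

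Comparison with $\{d\circ\Phi_j<a_j\}$, for suitable $a_j\to a$, bounds the minimum by $\int_{B(y,a)}(\operatorname{div}X-h)+o(1)$. On the other hand, with $\zeta_j=|X\circ\Phi_j|1_{V_j}$, (6.4) bounds it below by
$$\int_{\partial F_j}(1-\zeta_j)+\int_{F_j\cap V_j}(\operatorname{div}X-h)\circ\Phi_j+|F_j\setminus V_j|-o(1).$$
It follows that $F_j\to B(y,a)$ and $P(F_j)\to4\pi\sin^2a$. It also follows that $H\to2\cot a$ boundedly in measure on $\partial F_j$.

One component $K_j$ carries all but $o(1)$ of the volume. Otherwise we could divide the components into two groups of definite volume. By Lemma 7.1 this would contradict the strict subadditivity of the isoperimetric profile of $S^3$. The domain $K_j$ satisfies (4.1). Its complement is not small by Lemma 7.3, so $K_j$ is small.

**Step 2: the flux cannot escape.** By Proposition 4.1, $\lim r_K$ is $0$ or $a$. For small fixed $t$, (4.2) and (4.3) give $t_j\in(t,2t)$ with $P(\{r<t_j\})\le Ct^2$. These sets lie in $\Omega$, so they are small by Lemma 2.1(c).

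If $r_K\to0$, they contain $K_j$, and this contradicts Lemma 7.3 as $t\to0$. So $r_K\to a$.

By Lemma 7.1 and (4.2), $r$ has a $1$-Lipschitz limit $\bar r\ge a$ on $B$. It equals $a$ on $B(y,a)$, and hence $\bar r<\pi/2$. Lemma 7.3 with $t=2a$ shows that $\bar r\not\equiv a$.

**Step 3: the limit.** Let $O$ be a component of $\{\bar r>a\}$, and let $\chi$ be as in §5. Apply Lemma 7.1 to $\chi(\rho)I_j\sigma$, multiplied by cutoffs in $r$ supported in $(a,\pi/2)$. By (4.2) and (6.3), $\chi(\rho)I_j\sigma$ converges over $O$ to a constant vector $z$. Since $\rho$ approaches $\{0,1\}$ in measure, $|z|$ is $0$ or $1$.

If $z=0$, then $\rho\to0$ over $O$ and $\bar r$ is constant on $O$. This is impossible, because $\bar r=a$ on the nonempty set $\partial O\cap B$.

So $\rho\to1$ over $O$. Pairing with $\Phi_j$ gives $\bar r=d(z,\cdot)$ on $O$. Hence $O$ is open and closed in the connected set $B\setminus\bar B(z,a)$, and equals it. Since $O$ misses $B(y,a)$, we conclude that $z=y$. ∎

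**Proposition 7.5.** *Let $y\in U$, let $H_y$ be the open hemisphere centred at $y$, and let $C\subset H_y\setminus\{y\}$ be compact. There are a ball $B\subset U$ centred at $y$ and a chart over some $U'\supset C$ that agrees with the given chart over $B\cap U'\ne\emptyset$. We may arrange that $B\cup U'\supset B(y,1)$.*

*Proof.* Apply Proposition 7.4 at four linearly independent points $y_i\in B$ close to $y$, with $a$ very small. We obtain functions $r_i$ and sections $\sigma_i$. Let
$$U'=\bigcap_i\{a<d(y_i,\cdot)<\pi/2\},$$
which is connected and has the required size.

Let $V_j'$ be the set where every $r_i$ lies in $[a+t_j,\pi/2-t_j]$ and the Gram matrix of the $\sigma_i$ is within $\eta_j$ of that of the $y_i$. On this set each $\rho_i$ is close to one. Let $I_j'$ be the isometric polar factor of the linear map $\sigma_i\mapsto y_i$. By (4.2), (6.3) and the coarea formula, (C1) holds for suitable $t_j,\eta_j$ tending slowly to zero.

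The resulting constant density is at least one, by Proposition 7.4 over $B\cap U'$. It is at most one, by (4.3) on $\{a<r_1<2a\}$. So this is a chart, and it agrees with the old one over $B\cap U'$. ∎

## 8. Proofs of Theorem A and Corollary B

**Step 1: the limit space.** Germs of charts, modulo agreement, form an étale space over $S^3$. It is nonempty by Lemma 6.2 and Hausdorff by Lemma 7.2. By Proposition 7.5, every germ continues over a ball of radius one. So it is a covering space of $S^3$ and has a global section $\mathfrak s$.

Let $\Gamma=\{\gamma\in O(4):\gamma\mathfrak s=\mathfrak s\}$. By Lemma 7.2, charts representing $\mathfrak s$ overlap in $M_j$ only through elements of $\Gamma$, up to vanishing volume.

Suppose $\gamma\in\Gamma$ and $\gamma x\ne\pm x$ for some $x$. By Proposition 7.5, a single chart represents $\mathfrak s$ near both $x$ and $\gamma x$. In that chart, disjoint sets have disjoint preimages, which contradicts $\gamma\mathfrak s=\mathfrak s$. Hence $\Gamma\subset\{\pm1\}$.

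Put $\mathbb X=S^3/\Gamma$. Finitely many charts represent $\mathfrak s$. Up to vanishing volume, they identify a subset of $M_j$, the *charted set*, with $\mathbb X$.

**Step 2: a global map.** Choose $r_1<1/2$ so that every ball of radius $r_1$ is relatively compact in the domain of one of these charts. Take $a\ll r_1$. Let $\xi$ be smooth, equal to $1$ on $[0,2a]$ and to $0$ on $[r_1/2,\infty)$, with $\xi'<0$ in between.

By compactness, finitely many functions $\xi(d(y,\cdot))$ define an embedding $F:\mathbb X\to\mathbb R^m$. Proposition 7.4 gives corresponding smooth functions $\xi(r_y)$ on $M_j$. They define maps $F_j:M_j\to\mathbb R^m$.

For $0<c<1$, (4.2) and (4.3) show that the volume of
$$\{2a<r_y<r_1/2,\ \rho_y>c\}\tag{8.1}$$
tends to that of the model shell. So (8.1) coincides with the charted shell, up to vanishing volume. Off this set, $\nabla\xi(r_y)\to0$ in $L^1$. By Proposition 7.4 and Lemma 7.1, $F_j\to F$ and $dF_j\to dF$ in measure on the charted set.

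Let $Q_j$ be the distance from $(F_j,dF_jdF_j^*)$ to the compact manifold $\{(F,dF\,dF^*)(x):x\in\mathbb X\}$. Fix a small $\eta>0$. Where $Q_j<2\eta$, some component of $F_j$ has gradient bounded below, so the point lies in one of the sets (8.1). Therefore $|\{\eta<Q_j<2\eta\}|\to0$.

On this set we have
$$|\nabla Q_j|\le C\Big(1+\sum_y(|T_y|+\rho_y^2)1_{\{2a<r_y<r_1/2\}}\Big).$$
By (4.2), the integral of $|\nabla Q_j|$ over it tends to zero. So for suitable $\eta_j\to0$, the smooth region $G_j^0=\{Q_j<\eta_j\}$ has vanishing boundary area. It differs from the charted set by vanishing volume. By Lemma 7.3, $G^0_j$ is large.

Let $\Psi_j$ be $F_j$ followed by the nearest-point projection to $F(\mathbb X)\cong\mathbb X$. The definition of $Q_j$ gives $\Psi_j^*g_0=(1+o(1))g_j$ uniformly on $G_j^0$. The multiplicity $n_j(x)=\#(\Psi_j^{-1}(x)\cap G_j^0)$ has total variation $O(P(G_j^0))$, and its integral tends to $|\mathbb X|$. Hence $n_j\to1$ in $BV(\mathbb X)$.

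**Step 3: a transplanted sweepout.** Suppose $\mathbb X=\mathbb{RP}^3$. The tubes $S_t$ about a closed geodesic, $0\le t\le\pi/2$, sweep out $\mathbb X$ with boundary area $\pi^2\sin2t$. The traces of $n_j-1$ on $\partial S_t$ tend to zero in $L^1$, uniformly in $t$. To see this, integrate along normal geodesics towards $t=\pi/4$, the direction in which the area element increases.

Since $n_j$ is lower semicontinuous, it is bounded by its traces. Therefore
$$P(G_j^0\cap\Psi_j^{-1}S_t)\le\pi^2+o(1)<A\quad\text{for all }t.$$
These sets form an $L^1$-continuous path from $\emptyset$ to $G_j^0$. So $G^0_j$ is small, a contradiction. Hence $\mathbb X=S^3$.

**Step 4: the length metric.** Let $Y_j=\Psi_j(\partial G_j^0)$, so that $\mathcal H^2(Y_j)\to0$. Over each component of $S^3\setminus Y_j$, the map $\Psi_j$ is a finite covering, possibly empty. By Crofton's formula, the pairs whose minimizing geodesic meets $Y_j$ have vanishing measure.

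Fix $\eta>0$. We can choose an $\eta$-net, of cardinality independent of $j$, such that:

- $n_j=1$ at its points;
- the segments between its points miss $Y_j$;
- each of its points is joined to all but $o(1)$ of $S^3$ by segments missing $Y_j$.

All these segments lift to $G_j^0$. Let $u$ be the intrinsic distance in $G_j^0$ to the lifted net. Then $u\le2\eta$ off a set of vanishing volume. By the coarea formula, some $t\in(2\sqrt\eta,3\sqrt\eta)$ has $\mathcal H^2(\{u=t\})=o(1)$. Put $G_j=\{u<t\}$.

Every point of $G_j$ is joined to the lifted net within $G_j$ by a path of length less than $3\sqrt\eta$. Also, $G_j$ contains the lifts of all net segments of length at most $\sqrt\eta$. Approximating geodesics by such segments gives
$$(1-o(1))\,d(\Psi_jx,\Psi_jx')\le d_{G_j}(x,x')\le d(\Psi_jx,\Psi_jx')+C\sqrt\eta+o(1).$$
Letting $\eta\to0$ slowly proves (1)–(3). By Lemma 7.3, $G_j$ is large, and Lemma 2.1(a) then gives (4). ∎

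*Proof of Corollary B.* Take $x_j\in G_j$, so that $G_j\subset B(x_j,4)$. Buser's $(1,1)$-Poincaré inequality gives $|B(x_j,6)\setminus G_j|\to0$. By Bishop–Gromov, $G_j$ is $o(1)$-dense in $B(x_j,5)$. Since $M_j$ is connected, this ball is all of $M_j$. Hence the volumes converge.

The Cheeger–Colding segment inequality, applied to approximations of $|\nabla1_{G_j^0}|$, shows that minimizing geodesics between all but a vanishing measure of pairs stay in $G_j^0$. Such pairs are $o(1)$-dense. This gives the lower bound for distances, and Theorem A gives the upper bound.

For noncollapsing sequences with a lower Ricci bound and bounded diameter, the intrinsic flat and Gromov–Hausdorff limits agree [MP]. ∎

## 9. Proof of Theorem C

The metrics are a version of the drawstrings of [KX]. The new point is the sharp bound on MinA.

**The metrics.** Write $g_0=dr^2+\sin^2r\,d\theta^2+\cos^2r\,dt^2$, and let $c=\{r=0\}$. Put $s=\sin r$, $u_0=\log\cos r$ and $h_0=ds^2+s^2(1-s^2)d\theta^2$. Then $g_0=e^{-2u_0}h_0+e^{2u_0}dt^2$. Gradients, Laplacians and integrals in this construction refer to $h_0$.

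Let $w_j=N\vartheta(j^{-1}\log\log(1/s))$, where $\vartheta$ is a smooth step from $0$ at $1$ to $1$ at $2$. Then $\int|\nabla w_j|^2\log(1/s)=O(1/j)$.

Let $\beta_j$ be radial cutoffs equal to one on $\operatorname{supp}w_j$, with supports shrinking to $s=0$. Fix a radial bump $\beta$ of integral one, supported in $\{1/4<s<1/2\}$. Let $\phi_j$ be the radial solution, vanishing for $s\ge1/2$, of
$$-\Delta\phi_j=S_j-m_j\beta,\qquad S_j=2|\nabla w_j|^2+10e^{2N}\beta_j,\qquad m_j=\int S_j.$$
Integration gives $|s\phi_j'|\le m_j\to0$ and $0\le\phi_j\le C\int S_j\log(1/s)\to0$. Define
$$g_j=e^{2\phi_j+2w_j}(dr^2+\sin^2r\,d\theta^2)+e^{-2w_j}\cos^2r\,dt^2.$$
For large $j$, these metrics satisfy the stated bi-Lipschitz bounds. They converge smoothly to $g_0$ away from $c$, so their volumes converge to $2\pi^2$.

The metric $e^{-2u}h+e^{2u}dt^2$ has scalar curvature $2e^{2u}(\mathsf K_h-|\nabla u|_h^2)$. Hence
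$$R_{g_j}=e^{-2w_j-2\phi_j}\Big(6+2\cos^2r\,\big[-\Delta\phi_j+2\langle\nabla u_0,\nabla w_j\rangle-|\nabla w_j|^2\big]\Big).$$
The square bracket is at least $9e^{2N}$ on $\operatorname{supp}w_j$, and at least $-o(1)$ elsewhere. So $R_{g_j}\ge6-o(1)$.

**Failure of convergence.** By [HLS, Theorem A.1], uniformly bi-Lipschitz metrics subconverge to a metric $d_\infty$ on $S^3$, both uniformly and in the intrinsic flat sense. Generic geodesics avoid $c$, so $d_\infty\le d_{g_0}$. Along $c$ we have $d_\infty\le e^{-N}d_{g_0}$. A $1$-Lipschitz surjection of a compact metric space onto itself is an isometry. So $(S^3,d_\infty)$ is not isometric to the unit sphere.

**The bound on MinA.** Suppose that $\Sigma_j$ are closed $g_j$-minimal surfaces of area at most $4\pi-\eta$. The torus $\{r=\text{const}\}$ is an orbit of area $4\pi^2e^{\phi_j}\sin r\cos r$, so it is strictly mean convex for $s\le1/4$. By the maximum principle, $\Sigma_j$ meets $\{s\ge1/4\}$. A subsequence therefore converges on $S^3\setminus c$ to a nonzero stationary integral varifold $V$ of mass less than $4\pi$. Extend $V$ by zero across $c$.

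Let $\iota$ be the rotation by $\pi$ about $c$. We claim that $V'=V+\iota_\#V$ is stationary in $S^3$. On a plane with unit normal $\nu$,
$$\operatorname{div}(\xi(r)\nabla r)=\xi'(1-\nu_r^2)+\xi\cot r\,(\nu_r^2+\nu_t^2)-\xi\tan r\,(1-\nu_t^2).$$
Testing with cutoffs $\xi$ that increase from $0$ to $1$ near $c$ gives
$$\int_{\{r<1/2\}}\frac{\nu_r^2+\nu_t^2}{r}\,dV<\infty.$$
If a smooth field $X$ is tangent to $c$ along $c$, then $\langle\nabla^Vr,X\rangle=O(|\nu_r\nu_t|+r)$. The error in cutting $X$ off at distance $\epsilon$ from $c$ therefore tends to zero, and $\delta V(X)=0$. For any $X$, the field $X+\iota^*X$ is tangent to $c$. This proves the claim.

The $\Sigma_j$ have bounded $g_0$-area, so they subconverge to a rectifiable cycle mod $2$. By White's theorem on the compatibility of varifold and flat convergence [Wh], this cycle equals the mod $2$ reduction $[V]$ away from $c$. Since $c$ has zero area, $[V]$ is a cycle in $S^3$. Hence so is $[V']$.

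The mass of $V'$ is less than $8\pi$. By monotonicity for the cone over $V'$ in $\mathbb R^4$, all its densities are less than two. The link of a tangent cone is thus a multiplicity-one geodesic net with at worst triple junctions. Tangent cones of $V'$ are cycles mod $2$ [Wh], which excludes triple junctions. So each link is a single great circle.

By Allard's regularity theorem, $V'$ is a smooth embedded minimal surface of multiplicity one. By Frankel's theorem it is connected. The nonzero cycle $[V]$ is supported in it, so the constancy theorem gives $V=V'$. This contradicts $\|V'\|=2\|V\|>0$. Hence $\liminf\operatorname{MinA}(g_j)\ge4\pi$. ∎
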